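# A non-Gaussian scaling limit for Brownian polymers with Riesz repulsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Brownian motion on $[0,T]$ in $\mathbb R^d$, weighted by its Riesz energy $\iint|B_t-B_s|^{-\lambda}\,ds\,dt$, for $d\ge32$ and $\lambda$ slightly below the critical value $4$. We prove three facts. (a) The polymer measure exists without cutoff, at every coupling. (b) As $T\to\infty$, the rescaled path converges in law to a process that depends on neither the coupling nor the cutoff. (c) This process is not Gaussian, and its range has Hausdorff dimension $\lambda/2$. The proofs use transfer operators of increasing memory, together with a contraction estimate showing that the microscopic parameters are forgotten.

*Keywords:* Brownian motion, Riesz potential, polymer measure, scaling limit, renormalization.

## 1. Introduction

Let $B$ be a standard Brownian motion in $\mathbb R^d$. For $d=1$, Deya, Nualart and Tindel [7] describe the fluctuations, under Wiener measure, of the $L^2$ modulus of continuity of the Riesz potential $x\mapsto\int_0^T|B_v+x|^{-\gamma}dv$. Such functionals interest them as Hamiltonians of self-repelling polymers, like the one in [11]. The underlying question is what the path looks like once it has been weighted.

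We take up this question for the Riesz potential itself. For $d/2<\gamma<d$, its squared $L^2$ norm is a multiple of $\iint|B_t-B_s|^{-\lambda}ds\,dt$, where $\lambda=2\gamma-d$. This integral diverges on the diagonal when $\lambda\ge2$. For a coupling $g>0$ and a cutoff $a>0$, we therefore set
$$
dQ_T^{g,a}=\frac1{Z_T^{g,a}}\exp\Big(-g\iint_{0\le s<t\le T,\ t-s>a}|B_t-B_s|^{-\lambda}\,ds\,dt\Big)\,d\mathbf P .
$$
Under Brownian scaling the energy at time scale $t$ is of order $gt^{2-\lambda/2}$, so $\lambda=4$ is critical. We address two problems for $\lambda<4$.

(1) The first is to remove the cutoff. Chen and Rosen [6] showed that subtracting the mean renormalizes the energy when $2\le\lambda<\min(3,d)$. The three-dimensional polymer measure of Westwater [19] and Bolthausen [2] has the homogeneity of the case $\lambda=3$. We construct the measure at the far end of the subcritical range.

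**Theorem 1.1.** *Let $d\ge32$. There is $\varepsilon_0>0$ such that, for $4-\varepsilon_0<\lambda<4$ and all $g,T>0$, the measures $Q_T^{g,a}$ converge weakly on $\mathcal C([0,T];\mathbb R^d)$ as $a\to0$.*

We denote the limit by $Q_T^{g,0}$.

(2) The second problem is the shape of a long polymer. Our main result is the following.

**Theorem 1.2.** *Let $d\ge32$. There are $\varepsilon_0,g_0>0$ such that, for $4-\varepsilon_0<\lambda<4$, there is a continuous process $X=(X_t)_{t\in[0,1]}$, whose law depends only on $d$ and $\lambda$, with the following properties.*

(i) *Let $g>0$ and $a\ge0$ satisfy $ga^{2-\lambda/2}\le g_0$. Under $Q_T^{g,a}$, as $T\to\infty$,*
$$
\Big(\frac{B_{Tt}}{g^{1/\lambda}\,T^{2/\lambda}}\Big)_{t\in[0,1]}\xrightarrow{(d)}X\qquad\text{in }\mathcal C([0,1];\mathbb R^d),
$$
*and all moments of the endpoint converge.*

(ii) *We have $\mathbf E|X_t-X_s|^2\asymp|t-s|^{4/\lambda}$. Almost surely, $X$ is Hölder continuous of every order below $2/\lambda$, and $X([0,1])$ has Hausdorff dimension $\lambda/2$.*

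(iii) *We have $X_1\ne0$ almost surely and $\mathbf P(|X_1|>r)\le C\exp(-cr^{\lambda/(\lambda-2)})$. Since $\lambda/(\lambda-2)>2$, the process $X$ is not Gaussian.*

Some comments place this result in context.

- For $a=0$ the coupling is arbitrary. The limit is universal, down to the amplitude in $Q_T^{g,a}[|B_T|^2]\sim\mathbf E[|X_1|^2]\,g^{2/\lambda}T^{4/\lambda}$.
- The normalization $T^{2/\lambda}$ is the one predicted in the physics literature for $2<\lambda<4$ and $\lambda<d$; see [16, 13, 3]. The tail exponent in (iii) is the one given by Fisher's law [9]. The content of Theorem 1.2 is that the law of the whole path converges on this scale.
- The nearest rigorous results concern the size of the path. Mueller and Li [14] prove linear growth, up to logarithms, for the Coulomb polymer in $d=3$. Schmidt and Sellke [17] prove superdiffusive lower bounds for polynomial pair potentials. For self-avoiding walk in $d\ge5$ the limit is Brownian [5, 10]. Slightly below a critical dimension, a non-Gaussian fixed point is constructed in [4] and critical exponents of long-range models are computed in [18]. These two works do not treat the law of the path.
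- We do not reach the whole predicted range. The restriction on $\lambda$ provides a small parameter. The restriction on $d$ only provides negative moments of increments, and is surely not optimal.

The method has three ingredients.

(a) We keep only the interactions with $t-s\le L$. The resulting chain is diffusive, with a constant $D$ that we read off a transfer operator by Nagaev's spectral method [15].

(b) We multiply $L$ by a large number $K$. The new interactions have size $u=L^2(DL)^{-\lambda/2}$. They increase $D$, and this keeps $u$ small at all scales. Two devices let the induction close with fixed constants: a weighted norm that tolerates atypical pasts, and a small ball estimate with an exponent below $d$, which improves under summation. A scale by scale flow of the diffusivity appears, for a different model, in [1].

(c) We differentiate the polymer measure in its microscopic parameters and follow the derivative through the scales. As in Wilson's theory [20], it splits into a constant, a change of $D$, and a remainder. The constant cancels, the change of $D$ does not grow although $D$ does, and the remainder contracts.

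Section 2 reduces the theorems to uniform estimates and studies a single scale. Section 3 passes from one scale to the next. Section 4 proves the contraction and concludes.

## 2. Polymers with finite memory

### 2.1. Reduction of the problem

Put $\varepsilon=4-\lambda$. Let $\mathbf P_t$ be the law on $[0,t]$ of Brownian motion with variance $\sigma^2$ per coordinate, and set
$$
Q_{\sigma,a}(d\omega)=Z^{-1}e^{-H(\omega)}\mathbf P_1(d\omega),\qquad H(\omega)=\iint_{0\le s<t\le1,\ t-s>a}V(\omega_t-\omega_s)\,ds\,dt .
$$
For $V=|\cdot|^{-\lambda}$, the process in Theorem 1.2(i) has law $Q_{\sigma,a/T}$ with $\sigma=(gT^{\varepsilon/2})^{-1/\lambda}$.

From now on $a$ denotes the rescaled cutoff. The number $u_0=a^{\varepsilon/2}\sigma^{-\lambda}$ is the quantity required to be at most $g_0$ in the theorem. To justify differentiations we work with
$$
V(x)=(\delta^2+|x|^2)^{-\lambda/2},\qquad 0<\delta\le\sigma\sqrt a .
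$$
An *observable* $\Phi$ is the average over $O\in O(d)$ of $\exp(\imath\int_0^1\rho(t)\cdot O\omega_t\,dt+\imath\xi\cdot O\omega_1)$, with $\rho$ continuous and $\xi\in\mathbb R^d$. Observables determine $O(d)$-invariant laws on path space.

**Theorem 2.1.** *Let $d\ge32$. There are $\varepsilon_0,g_0,a_0>0$ such that the following holds for $Q=Q_{\sigma,a}$ whenever $0<\varepsilon\le\varepsilon_0$, $a\le a_0$, $u_0\le g_0$ and $\sigma\le\sigma_0$, where $\sigma_0$ is arbitrary. The constants do not depend on $\sigma,a,\delta$.*

(i) *With $\varrho^2=\sigma^2|t-s|+|t-s|^{4/\lambda}$, we have $Q[|\omega_t-\omega_s|^p]\le C_p\varrho^p$ for all $p\ge1$. If $|t-s|>2a$, then $Q[|\omega_t-\omega_s|^{-2}]\le C\varrho^{-2}$.*

(ii) *If $p\in\mathbb R^d$ and $|p|\sigma\sqrt a\le c$, then $\log Q[e^{p\cdot\omega_1}]\le C(1+\sigma^2|p|^2+|p|^{\lambda/2})$.*

(iii) *For every observable $\Phi$,*
$$
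|\partial_{\sigma^2}Q[\Phi]|\le C_\Phi,\qquad|\partial_aQ[\Phi]|\le C_\Phi\,\sigma^{2-\lambda}a^{\varepsilon/2-1}.
$$

*Proof of Theorems 1.1 and 1.2.* Integrate (iii) along segments of admissible parameters, then let $\delta\to0$ by dominated convergence. The bounds (i) and (ii) pass to this limit too. By (i) and Kolmogorov's criterion, the measures $Q_{\sigma,a}$ form a tight family.

The second bound in (iii) shows that $Q_{\sigma,a}$ has a limit $Q_{\sigma,0}$ as $a\to0$, with $|Q_{\sigma,a}[\Phi]-Q_{\sigma,0}[\Phi]|\le C\sigma^2u_0$. This proves Theorem 1.1.

The first bound shows that $Q_{\sigma,0}[\Phi]$ is Lipschitz in $\sigma^2$. Hence $Q_{\sigma,0}$ has a limit as $\sigma\to0$, which we take as the law of $X$, and
$$
|Q_{\sigma,a}[\Phi]-\mathbf E\Phi(X)|\le C_\Phi\sigma^2 .
$$
Together with the moment bounds, this gives Theorem 1.2(i).

By Fatou's lemma, $X$ satisfies (i) and (ii) with $\sigma=a=0$. The positive moments give the Hölder continuity and the upper bound on the dimension. The negative moment gives the lower bound on $\mathbf E|X_t-X_s|^2$. It also gives $\mathbf E\iint|X_t-X_s|^{-b}ds\,dt<\infty$ for $b<\lambda/2$, and Frostman's lemma yields the lower bound on the dimension. The tail estimate is Chernoff's inequality. $\square$

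### 2.2. Transfer operators

**Notation 2.2.** A *piece* is a continuous path $\omega$ on some interval $[0,t]$ with $\omega_0=0$. We write $\varnothing$ for the piece of duration $0$ and $\alpha\omega$ for concatenation. We put $\omega^*_s=\omega_t-\omega_{t-s}$ and $F^*(\omega)=F(\omega^*)$. The increment of $\omega$ over an interval $I$ is $Y_I$, and its total increment is $Y$.

Let $H_L(\omega)$ be the integral of $V(\omega_{t_2}-\omega_{t_1})$ over pairs with $a<t_2-t_1\le L$. Given a normalizing constant $\kappa$, set
$$
m_t(d\omega)=e^{\kappa t-H_L(\omega)}\mathbf P_t(d\omega),\qquad J(\alpha,\beta)=e^{H_L(\alpha)+H_L(\beta)-H_L(\alpha\beta)}\in(0,1].
$$
We write $m_t[F]$ for integrals, and omit $t$ when it is clear. Let $\mathfrak B$ be the space of bounded Borel functions of a piece that depend only on its last $L$ units of time. For $z\in\mathbb C^d$,
$$
P_z^tF(\alpha)=\int m_t(d\omega)\,J(\alpha,\omega)\,e^{z\cdot Y(\omega)}F(\alpha\omega)
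$$
defines a semigroup on $\mathfrak B$, analytic in $z$. We write $P^t=P_0^t$.

We shall often use the following consequence of time reversal. In an integral $m_t[A^*FA']$ with $A,A'\in\mathfrak B$, an initial or final stretch of duration $s$ on which $F$ does not depend can be integrated out, by replacing $A$ with $P^sA$, or $A'$ with $P^sA'$. The same holds with $P_z^s$ if the stretch carries the factor $e^{z\cdot Y}$.

Fix a constant $\Theta$, to be chosen in Section 3. We call $L$ **regular** if there are $\kappa\in\mathbb R$, $D>0$ and $O(d)$-invariant functions $\varphi,h\in\mathfrak B$, with $\inf\varphi>0$, that satisfy (R1)–(R3) below. We use the notation
$$
R=\sqrt{DL},\qquad R_\ell=\sqrt{D\ell},\qquad\|F\|=\sup|F|/\varphi,\qquad\nu(F)=m_L[h^*F],
$$
and call $\mathcal E=\{\varphi\}\cup\{J(\cdot,\beta)/\varphi^*(\beta):\beta\text{ a piece}\}$ the set of *ends*.

**(R1)** $0\le h\le\varphi$, $\varphi(\varnothing)\le2h(\varnothing)$, $P^th=h$ for all $t$, $\nu(h)=1$, $\nu(\varphi)\le2$, and $\|P^{3L}-h\otimes\nu\|\le1/4$.

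**(R2)** For $A,A'\in\mathcal E$, $t\in[L,6L]$, intervals $I\subset[0,t]$ with $L\le|I|\le2L$, $y\in\mathbb R^d$ and $r\le R$,
$$
m_t\big[A^*A'\,\mathbf 1_{\{|Y_I-y|\le r\}}\big]\le\Theta\,(r/R)^{31}e^{-|y|/R}.
$$

**(R3)** The eigenvalue of $P_z^{3L}$ near $1$ equals $\exp(\tfrac32LD\,z\cdot z+O(|z|^3))$ as $z\to0$.

Time reversal gives $\nu P^t=\nu$ and $\nu(J(\cdot,\beta))=h^*(\beta)$. Thus $\nu(A)\le2$ for every end $A$. The function $J(\alpha,\cdot)/\varphi(\alpha)$ has the form $A^*$ with $A\in\mathcal E$, so (R2) also contains operator bounds. The constant $1/\varphi(\varnothing)$ is an end, and it describes a free extremity.

### 2.3. Estimates at a regular scale

Here $L$ is regular, $3\le\lambda\le4$, and $c,C$ depend only on $d$ and $\Theta$.

**Lemma 2.3.** (i) *The bound (R2) holds for all $t\ge L$, with $C$ in place of $\Theta$.*

(ii) *There is $c_1>0$ such that, for $|z|\le c_1/R$, there are analytic $\chi(z)\in\mathbb C$ and $h_z\in\mathfrak B$ with $P_z^th_z=e^{t\chi(z)}h_z$ and the following properties. The functional*
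$$
\nu_z(F)=e^{-t\chi(z)}m_t[h_z^*e^{z\cdot Y}F]
$$
*does not depend on $t\ge L$, and $\nu_z(h_z)=1$. Moreover,*
$$
\|h_z-h\|+\|\nu_z-\nu\|\le CR|z|,\qquad L|\chi(z)-\tfrac12D\,z\cdot z|\le C(R|z|)^3,\tag{2.1}
$$
$$
\|P_z^t-e^{t\chi(z)}h_z\otimes\nu_z\|\le Ce^{-ct/L}\qquad(t\ge L).\tag{2.2}
$$

*Proof.* Summing (R2) over a covering by balls of radius $R$ gives $\|P_z^tA\|\le C$ for $A\in\mathcal E$, $t\in[L,2L]$ and $|z|\le1/(2R)$. Taking $A=\varphi$, we get $\|P_z^t\|\le C^{t/L}$ for $t\ge L$.

By (R1), it follows that $P^tA\le C\varphi$ for all $t\ge L$. If more than $2L$ units of time lie on one side of $I$, integrate out all but $L$ of them. This reduces (i) to (R2).

Cauchy's estimate gives $\|P_z^{3L}-P^{3L}\|\le CR|z|$ for small $R|z|$. Lemma A.1 then provides an analytic rank-one spectral projection $\Pi_z$ of $P_z^{3L}$, which commutes with the semigroup. The scalar by which $P_z^t$ acts on its range is measurable and multiplicative in $t$, analytic in $z$, and equal to $1$ at $z=0$. It is therefore $e^{t\chi(z)}$, with $\chi$ analytic and $|\chi|\le C/L$.

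Let $h_z$ be the multiple of $\Pi_zh$ normalized by $\nu_z(h_z)=1$ and $h_0=h$. By time reversal $\nu_z$ is a left eigenvector, so $\Pi_z=h_z\otimes\nu_z$. Now (2.1) follows from (R3) and Cauchy's estimate. For (2.2), write $t=3Ln+t_0$ with $t_0\in[L,4L)$ and use Lemma A.1. $\square$

We use the same formula for $\nu_z(F)$ when $F$ has a longer memory, taking $t$ at least as large as that memory.

**Lemma 2.4.** *Let $A,A'\in\mathcal E$, let $I\subset[0,t]$ have length $\ell\ge L$, and let $r\le2R_\ell$. Then*
$$
m_t[A^*A'\mathbf 1_{\{|Y_I-y|\le r\}}]\le C(r/R_\ell)^{31}e^{-|y|/(2R_\ell)}.\tag{2.3}
$$
*There are $K_0=K_0(d,\Theta)$ and $\Theta_0=\Theta_0(d)$, the latter **independent of $\Theta$**, such that for $\ell\ge K_0L$,*
$$
m_t[A^*A'\mathbf 1_{\{|Y_I-y|\le r\}}]\le\Theta_0(r/R_\ell)^{31}e^{-2|y|/R_\ell}.\tag{2.4}
$$

*Proof.* Call $p_I$ the left-hand side, and write $I=[t_1,t_2]$.

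*Step 1. Bounded $\ell/L$.* For $\ell\le2L$, use Lemma 2.3(i). For $\ell\ge2L$, let $I^-=[t_1,t_2-L]$ and integrate out what follows $I^-$. For $r\le CR$, Lemma 2.3(i) gives
$$
p_I\le C(r/R)^{31}\,m_{t_2-L}\big[A^*\varphi\,e^{-|y-Y_{I^-}|/R}\big].\tag{2.5}
$$
Removing blocks one at a time in the same way bounds $m_{t_2-L}[A^*\varphi\,e^{|Y_{I^-}|/(2R)}]$ by $C^{\ell/L}$. This proves (2.3) for bounded $\ell/L$, so it remains to prove (2.4).

*Step 2. Large balls.* Apply (2.2) to the middle $\ell-2L$ units of $I$. The two remaining parts of $[0,t]$ define a functional on $\mathfrak B$ and an element of $\mathfrak B$. Both are analytic in $z$ and bounded by $C$, by Lemma 2.3(i). Hence, for $\ell\ge3L$ and $|z|\le c_1/R$,
$$
m_t[A^*A'e^{z\cdot Y_I}]=e^{\ell\chi(z)}q(z)+O(e^{-c\ell/L}),\qquad q(0)=\nu(A)\nu(A')\le4,\tag{2.6}
$$
with $q$ analytic and bounded by $C$. Decrease $c_1$ so that, on this domain,
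$$
|q|\le5,\qquad\operatorname{Re}\chi(p+\imath\xi)\le D(|p|^2-|\xi|^2/4).
$$

We use Esseen's smoothing argument [8]. Choose $b\ge0$ with $b\ge1$ on the unit ball and with a bounded Fourier transform supported in the unit ball. Let $p=2y/(|y|R_\ell)$, or $p=0$ if $y=0$. Then
$$
\mathbf 1_{\{|x-y|\le r\}}\le e^{4-2|y|/R_\ell}\,e^{p\cdot x}\,b((x-y)/r).
$$
If $r\ge r_0:=2R/c_1$ and $\ell/L$ is large, Fourier inversion only involves (2.6) at points $p+\imath\xi$ of its domain. It gives
$$
p_I\le e^{-2|y|/R_\ell}\big(C_d(r/R_\ell)^d+Ce^{-c\ell/L}\big),
$$
with $C_d$ depending only on $d$. Since $r\ge r_0$, the first term dominates for large $\ell/L$. This proves (2.4) for $r\ge r_0$.

*Step 3. Small balls.* For $r<r_0$, use (2.5). Cover $\mathbb R^d$ by balls of radius $r_0$ and apply Step 2 to $I^-$. We obtain
$$
p_I\le C(r/R)^{31}(R/R_\ell)^de^{-2|y|/R_\ell}=C(R/R_\ell)^{d-31}(r/R_\ell)^{31}e^{-2|y|/R_\ell}.
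$$
Since $d>31$, the prefactor is at most $1$ when $\ell/L$ is large. $\square$

In the same setting, (2.3) implies, uniformly in $y$ and in $0\le b\le30.5$,
$$
m_t[A^*A'e^{|Y_I|/(4R_\ell)}]\le C,\qquad m_t[A^*A'|Y_I-y|^{-b}]\le CR_\ell^{-b}.\tag{2.7}
$$
If $t\ge2L$, every $\omega_s$ is an increment over an interval of length at least $L$, or a difference of two such increments. So all moments of $\omega_s/R_t$ are bounded as well.

For a function $G$ on $\mathbb R^d$ and $\ell\ge L$, define
$$
\Gamma_\ell[G](z)=e^{-\ell\chi(z)}m_\ell[h_z^*e^{z\cdot Y}G(Y)h_z].
$$
Let $v$ be the convolution of $|\cdot|^{-\lambda}$ with the standard Gaussian density, extended analytically to $\mathbb C^d$, and put $c_\lambda=v(0)$. The heat equation and homogeneity give
$$
\Delta v(0)=-\lambda c_\lambda,\qquad\Delta^2v(0)=\lambda(\lambda+2)c_\lambda .
$$

**Lemma 2.5.** *If $\delta\le R$, $|\zeta|\le c$ and $\gamma$ is a multi-index with $|\gamma|\le2$, then*
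$$
R_\ell^{\lambda+|\gamma|}\,\Gamma_\ell[\partial^\gamma V](\zeta/R_\ell)=\partial^\gamma v(\zeta)+O\big((L/\ell)^{1/12}\big).
$$

*Proof.* Use units in which $R_\ell=1$, so that $R=(L/\ell)^{1/2}$. By (2.1) and (2.2),
$$
\Gamma_\ell[e^{\imath\xi\cdot x}](\zeta)=e^{\imath\xi\cdot\zeta-|\xi|^2/2}+O\big((1+|\xi|^3)R\big)
$$
when the error term is small. Otherwise the same estimate is immediate from (2.7).

Up to a constant factor, $V(x)=\int_0^\infty\theta^{\lambda/2-1}e^{-\theta\delta^2}e^{-\theta|x|^2}d\theta$. Replace $e^{-\theta\delta^2}$ by $\mathbf 1_{\{\theta\le n\}}$. This changes $\partial^\gamma V(x)$ by at most $C(\delta^2+n^{-1})|x|^{-\lambda-|\gamma|-2}$, whose integral is controlled by (2.7).

The truncated function is a mixture of Gaussians. Inserting its Fourier representation in the display above produces an error $O(n^5R)$. Take $n=R^{-1/6}$. $\square$

## 3. From one scale to the next

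Let $L'=KL$, and mark quantities at scale $L'$ with a prime. Put
$$
u=L^2R^{-\lambda},\qquad\tau=\frac{\lambda c_\lambda}d\int_L^{L'}\ell R_\ell^{-\lambda}\,d\ell .
$$
If $K^\varepsilon\le2$, then $\tau\asymp u\log K$. Constants $c,C$ do not depend on $K$. The symbol $\vartheta$ stands for any quantity of the form $Ce^{-cK}$, so it absorbs powers of $K$.

**Proposition 3.1.** *There is $\Theta=\Theta(d)$ such that the following holds for all large $K$. Suppose that $L\ge a$ is regular, $\delta\le R$, $K^\varepsilon\le2$ and $u\le e^{-K}$. Then $L'$ is regular, and:*

(a) $\varphi/10\le\varphi'\le2\varphi$ *and* $L'|\kappa'-\kappa|\le CK^2u$.

(b) $D'=D(1+\tau+O(u))$.

(c) *For $|z|\le c/R'$, $t\in[L',4L']$ and $A\in\mathcal E$,*
$$
L'|\chi'(z)-\chi(z)|\le\vartheta,\qquad|h_z'|\le C\varphi,\qquad m_t\big[A^*e^{|z||Y|}|h_z'-h_z|\big]\le\vartheta .
$$

*Proof.* Call a pair of times *new* if its separation lies in $(L,L']$. Let $S_z^t$ be the semigroup with memory $L'$, still normalized by $\kappa$. It acts on $\mathfrak B'$, which we equip for now with the norm $\sup|F|/\varphi$. We take $|z|\le c/R_{L'}$, with $c$ so small that (2.7) bounds all the exponential moments below.

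By (2.7), the energy $W$ of the new pairs inside a piece of duration $t\le6L'$ satisfies
$$
m_t[A^*A'W]\le CK^2u\qquad(A,A'\in\mathcal E).\tag{3.1}
$$
Since $(1-e^{-W})^2\le W$, the Cauchy–Schwarz inequality shows that removing a factor $e^{-W}$ costs at most $\vartheta$.

*Step 1. Approximation by an operator of rank one.* In $S_z^{3L'}F(\alpha)$, remove the new pairs that lie inside the added piece. The remaining new pairs have one point in $\alpha$. Their energy $W_0$ need not be small, but it involves only the first $L'$ units of the added piece. The function $F$ involves only the last $L'$ units.

Applying (2.2) to the middle third gives
$$
\|e^{-3L'\chi}S_z^{3L'}-\tilde h_z\otimes\nu_z\|\le\vartheta,\qquad\tilde h_z=e^{-L'\chi}P_z^{L'}[e^{-W_0}h_z].\tag{3.2}
$$
Here $\|\tilde h_z\|\le C$, $0\le\tilde h_0\le h$ and $\tilde h_0(\varnothing)=h(\varnothing)$.

When $\alpha$ is itself integrated over a duration $t\ge L'$, the pairs in $W_0$ lie inside a piece of duration $t+L'$. So (3.1) yields
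$$
m_t\big[A^*e^{|z||Y|}|\tilde h_z-h_z|\big]\le\vartheta\qquad(L'\le t\le4L').\tag{3.3}
$$
In particular $|\nu_z(\tilde h_z)-1|\le\vartheta$.

*Step 2. The new eigenfunction.* Lemma A.1, with $N=0$, gives an analytic rank-one spectral projection $\hat\Pi_z$ of $S_z^{3L'}$, within $\vartheta$ of $\tilde h_z\otimes\nu_z$. The function $\hat h_z=\hat\Pi_zh_z$ satisfies $\|\hat h_z-\tilde h_z\|\le\vartheta$, so it obeys (3.3) too.

At $z=0$ the eigenvalue is real and positive, and $\hat\Pi_0$ is a limit of positive operators. Thus $\hat h_0\ge0$. As in Lemma 2.3,
$$
S_z^t\hat h_z=e^{t(\chi(z)+\psi(z))}\hat h_z,
$$
with $\psi$ analytic, $\psi(0)$ real and $L'|\psi|\le\vartheta$.

Set $\kappa'=\kappa-\psi(0)$ and $\chi'=\chi+\psi-\psi(0)$. By (3.1) and (3.3), the number $e^{-L'\chi'}m'_{L'}[\hat h_z^*e^{z\cdot Y}\hat h_z]$ is within $\vartheta$ of $1$. Divide $\hat h_z$ by its square root to define $h_z'$. Then (c) holds. Once $L'$ is known to be regular, these are the objects of Lemma 2.3, by analytic continuation from $z=0$.

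*Step 3. The diffusion constant.* Apply $\nu_z$ to the eigenvalue equation. This gives $e^{t\psi}\nu_z(\hat h_z)=\nu_z(e^{-W^t}\hat h_z)$, where $W^t$ is the energy of the new pairs whose later point lies in the last $t$ units of time. Differentiating at $t=0$,
$$
\psi(z)\,\nu_z(\hat h_z)=-\nu_z(w\hat h_z),\qquad w=\int_L^{L'}V(\text{increment over the last $\ell$ units})\,d\ell .
$$
By (2.7), the $L^2$ norm of $w$, with the exponential weight included, is at most $CKu/L$. Hence $L'|\psi|\le CK^2u$. The Cauchy–Schwarz inequality and (3.3) give
$$
L'\Big|\psi(z)+\int_L^{L'}\Gamma_\ell[V](z)\,d\ell\Big|\le\vartheta u .
$$
Since $\psi$ is $O(d)$-invariant, (R3) holds with $D'=D+\Delta\psi(0)/d$. By Cauchy's estimate and Lemma 2.5,
$$
D'-D=\frac1d\int_L^{L'}R_\ell^{2-\lambda}\big(\lambda c_\lambda+O((L/\ell)^{1/12})\big)\,d\ell+O(Du)=D(\tau+O(u)).
$$
This is (b). In particular $D\le D'\le2D$.

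*Step 4. Regularity.* Set $h'=h_0'$ and $\varphi'=h'+\varphi/10$. Since $h'\le(1+\vartheta)\varphi$, (a) holds.

Next, $\nu'(\varphi)\le\nu(\varphi)+\vartheta\le3$ by (3.3), so $\nu'(\varphi')\le2$. Also $h'(\varnothing)\ge(1-\vartheta)h(\varnothing)$, so $\varphi'(\varnothing)\le2h'(\varnothing)$. By time reversal $\hat\Pi_0=h'\otimes\nu'$. Changing the weight from $\varphi$ to $\varphi'$ multiplies operator norms by at most $20$, so (3.2) gives the last bound in (R1).

Because the interaction is repulsive, $J'\le J$, and $m_t'\le2m_t$ for $t\le6L'$. Each new end is at most $10$ times an old one. For $L'\le\ell\le2L'$ we have $R'/\sqrt2\le R_\ell\le2R'$. If $K\ge K_0$, then (2.4) gives (R2) at scale $L'$ with constant $200\cdot2^{16}\Theta_0$.

This number does not depend on $\Theta$. Choose $\Theta$ at least this large, and also large enough for (R2) to hold for free Brownian motion. $\square$

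Now put $L_k=aK^k$ for $k\ge-1$, and index all objects by the level $k$. At levels $-1$ and $0$ there is no interaction. These levels are regular with $\kappa=0$, $\varphi=h=1$ and $D=\sigma^2$.

**Corollary 3.2.** *Given a large $K$, there are $\varepsilon_0,g_0>0$ such that, if $\varepsilon\le\varepsilon_0$ and $u_0\le g_0$, Proposition 3.1 applies at every level $k\ge0$. Moreover $D_k\asymp\sigma^2+L_k^{\varepsilon/\lambda}$, with constants that may depend on $\varepsilon$.*

*Proof.* As long as the proposition applies, (b) gives $D_{k+1}^{\lambda/2}-D_k^{\lambda/2}\asymp\int_{L_k}^{L_{k+1}}\ell^{\varepsilon/2-1}d\ell$. Therefore
$$
D_k^{\lambda/2}\asymp\sigma^\lambda+\varepsilon^{-1}(L_k^{\varepsilon/2}-a^{\varepsilon/2}),
$$
with constants depending only on $d$. It follows that $u_k=L_k^{\varepsilon/2}D_k^{-\lambda/2}\le C(u_0+\varepsilon)$. This is at most $e^{-K}$ for small $g_0$ and $\varepsilon_0$, so the induction continues. The last assertion follows since $a^{\varepsilon/2}\le\sigma^\lambda$. $\square$

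Set $a_0=1/K$, and define the top level $k_*$ by $K\le1/L_{k_*}<K^2$. At that level, (2.6) shows that $m_1[1]\asymp\varphi(\varnothing)^2$. By (2.7), $m_1[H-H_L]\le CK^4u\,\varphi(\varnothing)^2$. Hence
$$
e^{\kappa_{k_*}}Z\asymp\varphi_{k_*}(\varnothing)^2.\tag{3.4}
$$

## 4. Loss of memory of the microscopic parameters

### 4.1. Windows and norms

Fix a time $s\in(0,1/2]$ and put $M=(\log K)^2$. Let $N(r)=[s-r,s+r]$ if $s\ge2r$; we call this interval *interior*. Otherwise let $N(r)=[0,3r]$, and call it *terminal*. For $0\le k\le k_*$, the *window* and the *core* of level $k$ are
$$
I_k=N(2L_k),\qquad\mathcal C_k=N(ML_{k-1}).
$$
They are nested: $\mathcal C_k\subset I_k\subset\mathcal C_{k+1}$.

For pieces on $N$, define the weight
$$
\Psi_k^N=\varphi_k^*\varphi_k\ \text{ if $N$ is interior},\qquad\Psi_k^N=\varphi_k/\varphi_k(\varnothing)\ \text{ if $N$ is terminal}.
$$
We also set $\Psi_k^{[0,1]}=\varphi_k(\varnothing)^{-2}$. For $N\subset N'$, put
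$$
\mathsf E_k^{N,N'}G(\omega)=\iint m_k(d\alpha)\,m_k(d\beta)\,J_k(\alpha,\omega)J_k(\omega,\beta)\,G(\alpha\omega\beta).
$$
Here $\alpha$ and $\beta$ fill the two components of $N'\setminus N$, and $\alpha$ is omitted if $N$ is terminal. In all our uses these components have length at least $2L_k$.

The following observation will be used constantly. The measure on $(\alpha,\beta)$ defined by $G\mapsto\mathsf E_k^{N,N'}(\Psi_k^{N'}G)(\omega)/\Psi_k^N(\omega)$ is a product of measures of the form $A^*A'm_t$ with $A,A'\in\mathcal E$. So (2.7) applies to $\alpha$ and $\beta$, uniformly in $\omega$. Also, by Proposition 3.1(a), we have $\Psi_k\asymp\Psi_{k-1}$, $J_k\le J_{k-1}$, and $m_k\le Cm_{k-1}$ on durations up to $K^2L_k$.

Inside the core we allow pieces to have jumps. A piece on a subinterval is extended by constants to any larger interval. Set
$$
|\eta|_N=\Big(\frac1{|N|}\int_N|\eta_t|^6dt\Big)^{1/6}+|Y(\eta)|,\qquad|\eta|_k=|\eta|_{I_k}/R_k .
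$$
Extension to a larger interval multiplies $|\eta|_N$ by at most $2$.

A *test function* of level $k$ is a Borel function $f$ of a piece on $I_k$ that is $C^3$ in directions given by pieces on $\mathcal C_k$. Its derivatives are required to grow at most cubically in $|\omega|_k$. Let $|f|_k(\omega)$ be the sum of the norms of its derivatives of orders $0,\dots,3$, with directions measured by $|\cdot|_k$. Define
$$
\|f\|_k^2=\sup_{\omega,\eta}\frac{1}{(1+|\eta|_k)^6\,\Psi_{k-1}^{\mathcal C_k}(\omega)}\iint m_{k-1}(d\alpha)\,m_{k-1}(d\beta)\,J_{k-1}(\alpha,\omega)J_{k-1}(\omega,\beta)\,\frac{|f|_k^2}{\Psi_{k-1}^{I_k}}(\alpha\eta\beta).
$$
Here $\omega$ and $\eta$ are pieces on $\mathcal C_k$, and $\alpha,\beta$ fill $I_k\setminus\mathcal C_k$. This is an $L^2$ norm outside the core and a weighted supremum inside it. It is $O(d)$-invariant. The ends of $I_k$ that enter $J_k$ and $\Psi_k$ lie outside the core, so these factors are never differentiated.

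Let $\nabla$ and $\Delta$ be the gradient and the Laplacian for the directions $x\mathbf 1_{[s,\infty)}$, $x\in\mathbb R^d$. Put $\Lambda_k(f)=m_k[\Delta f]$. Taking $\eta=\omega$ and integrating over the core gives
$$
m_{k-1}\big[|f|_k^2/\Psi_{k-1}^{I_k}\big]\le C\|f\|_k^2,\qquad|m_k[f]|+R_k^2|\Lambda_k(f)|\le C\|f\|_k.\tag{4.1}
$$
Conversely, a pointwise bound $|f|_k\le\theta\Psi_k^{I_k}(1+|\omega|_k)^3$ implies $\|f\|_k\le C\theta$.

For an interior window, set
$$
E_z=e^{-|I_k|\chi(z)}h_z^*e^{z\cdot Y}h_z,\qquad e_0=E_0,\qquad e_2=\frac1{2d}\Delta_zE_z\big|_{z=0}.
$$
We have $m[E_z]=1$ and $\Delta E_z=(z\cdot z)E_z$. Therefore
$$
m[e_0]=\Lambda(e_2)=1,\qquad m[e_2]=\Lambda(e_0)=0,\qquad\|e_0\|_k+R_k^{-2}\|e_2\|_k\le C .
$$
For a terminal window, set $e_0=h/h(\varnothing)$. Again $m[e_0]=1$ and $\|e_0\|_k\le C$.

### 4.2. The linearized step

In this subsection, unprimed objects have level $k$ and primed objects have level $k+1$. Let $W$ be the energy of the new pairs inside $I'$, and put $U=e^{(\kappa'-\kappa)|I'|-W}$, so that $m'=Um$ on $I'$. Define
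$$
\mathcal Sf=\mathsf E^{I,I'}(Uf),\qquad\mathcal S_0f=\mathsf E^{I,I'}f .
$$
Both operators preserve $O(d)$-invariance, and $m[\mathcal Sf]=m'[f]$.

**Lemma 4.1.** *We have $\|\mathcal S_0f\|_k\le C\|f\|_{k+1}$ and $\|\mathcal Sf-\mathcal S_0f\|_k\le CK^2u\|f\|_{k+1}$.*

*Proof.* Let $\langle\cdot\rangle$ denote the average over new pairs in $I'$, and let $x$ be the increment of a pair. By Hölder's inequality, a derivative of $W$ of order $r\le3$ in unit directions of level $k$ is at most $CK^2u\langle(R/|x|)^{2(\lambda+r)}\rangle^{1/2}$. This is why $|\cdot|_N$ uses an $L^6$ norm. Jensen's inequality then gives
$$
|U-1|_k\le CK^2u\,\mathfrak w,\qquad\mathfrak w=1+\langle(R/|x|)^{15}\rangle.\tag{4.2}
$$
It therefore suffices to prove that $\|\mathsf E^{I,I'}(Gf)\|_k\le C\|f\|_{k+1}$ whenever $|G|_k\le\mathfrak w$.

Factor $\mathsf E^{I,I'}=\mathsf E^{I,\mathcal C'}\mathsf E^{\mathcal C',I'}$ and apply the Cauchy–Schwarz inequality to each factor. For the integration over $I'\setminus\mathcal C'$, use the definition of $\|f\|_{k+1}$. For the integration over $\mathcal C'\setminus I$, use the moments provided by (2.7). The result is
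$$
\frac{|\mathsf E^{I,I'}(Gf)|_k^2}{\Psi^I}(\omega)\le C\|f\|_{k+1}^2\,(1+|\omega|_k)^6\;\mathsf E^{I,I'}(\Psi^{I'}\mathfrak w^2)(\omega).
$$

Now integrate over $I\setminus\mathcal C$, as in the definition of $\|\cdot\|_k$, and dominate the level $k$ weights by those of level $k-1$. We obtain an integral of level $k-1$ over the components of $I'\setminus\mathcal C$.

Every new pair spans an interval that meets one of these components in a length at least $L/3$. Conditionally on everything outside that component, (2.7) bounds the moment of order $30.3$ of $R/|x|$. Hence $\mathfrak w^{2.02}$ has a bounded integral, uniformly in the contents of the core. Hölder's inequality takes care of the factor $(1+|\omega|_k)^6$. $\square$

**Lemma 4.2.** *Let $K$ be large and $\|f\|_{k+1}\le1$.*

(i) *If $I$ and $I'$ are both interior or both terminal, then $\|\mathcal Sf-m'[f]e_0\|_k\le K^{-1/3}$.*

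(ii) *If both are interior and $f$ is $O(d)$-invariant, then $\mathcal Sf$ is within $K^{-9/8}$ of the span of $e_0$ and $e_2$.*

*Proof.* By Lemma 4.1 we may work with $\mathcal S_0$, since we shall gain slightly more than is claimed.

*Step 1. Taylor expansion in the core.* For pieces $\omega,\eta$ on $\mathcal C'$, set
$$
G(\omega;\eta)=\iint m(d\alpha)\,m(d\beta)\,J(\alpha,\omega)J(\omega,\beta)\,f(\alpha\eta\beta),
$$
where $\alpha,\beta$ fill $I'\setminus\mathcal C'$. Then $\mathcal S_0f=\mathsf E^{I,\mathcal C'}[G(\omega;\omega)]$.

The function $G$ depends on its first argument only through the first and last $L$ units of time. By the Cauchy–Schwarz inequality, its $\eta$-derivatives of order at most $3$, measured with $|\cdot|_{k+1}$, are bounded by $C\Psi^{\mathcal C'}(\omega)(1+|\eta|_{k+1})^3$. Let $G_r$ be the $r$th derivative at $\eta=0$.

Write $|\eta|_\flat=|\eta|_{\mathcal C'}/R$, so that $|\eta|_{k+1}\le CK^{-1/2}|\eta|_\flat$. Say that a function $F$ on $\mathcal C'$ has *size* $\theta$ if $|F|_k\le\theta\Psi^{\mathcal C'}(1+|\omega|_\flat)^3$. By (2.7), this implies
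$$
\|\mathsf E^{I,\mathcal C'}F\|_k\le CM^{3/2}\theta .
$$

Use Taylor's formula when $|\omega|_{k+1}\le1$, and bound each term separately otherwise. We find that $G(\omega;\omega)-G_0$ has size $CK^{-1/2}$, and that
$$
G(\omega;\omega)-G_0-G_1[\omega]-\tfrac12G_2[\omega,\omega]\quad\text{has size }CK^{-3/2}.
$$

Let $\bar\omega=Y(\omega)\mathbf 1_{[s,\infty)}$. The difference $\omega-\bar\omega$ vanishes outside $\mathcal C'$, which occupies a fraction $O(M/K)$ of $I'$. Hence $|\omega-\bar\omega|_{k+1}\le C(M/K)^{1/6}K^{-1/2}|\omega|_\flat$. It follows that $G_2[\omega,\omega]-G_2[\bar\omega,\bar\omega]$ has size $CM^{1/6}K^{-7/6}$.

*Step 2. Proof of (i).* Apply (2.2) to each component of $\mathcal C'\setminus I$. It shows that $\mathsf E^{I,\mathcal C'}G_0$ is within $Ce^{-cM}$ of a multiple of $e_0$. So $\mathcal Sf$ is within $CM^{3/2}K^{-1/2}$ of a multiple of $e_0$. Apply $m$ and use (4.1) to identify the multiple.

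*Step 3. The polynomial terms.* Call an error *negligible* if its norm is at most $CM^Ce^{-cM}$. This is smaller than any power of $1/K$.

Let $F$ depend only on the two ends of $\mathcal C'$, with $|F|\le\Psi^{\mathcal C'}$. For $|z|\le c/(R\sqrt M)$, two applications of (2.2) give
$$
\mathsf E^{I,\mathcal C'}(e^{z\cdot Y}F)=q(z)E_z+e^{z\cdot Y}r_z .
$$
Here $q$ and $r_z$ are analytic in $z$, the function $r_z$ depends only on the ends of $I$, and $|r_z|\le Ce^{-cM}\Psi^I$.

Differentiate at $z=0$. Up to negligible errors, the images of $G_0$ and $G_2[\bar\omega,\bar\omega]$ lie in the span $\mathcal V$ of the derivatives of $E_z$ at $z=0$ of order at most two.

For the linear term, write $\omega=\omega^{\rm in}+\omega^{\rm out}$, where $\omega^{\rm in}$ carries the increments in the middle half $\mathcal C^\circ$ of $\mathcal C'$.

- Integrating $G_1[\omega^{\rm out}]$ over $\mathcal C'\setminus\mathcal C^\circ$ leaves a function of the ends of $\mathcal C^\circ$, bounded by $C\Psi^{\mathcal C^\circ}$. By (2.2), its image on $I$ is a multiple of $e_0$, up to a negligible error.
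- Integrating $G_1[\omega^{\rm in}]$ over $\mathcal C'\setminus\mathcal C^\circ$ gives, by (2.2), $h^*h$ times a fixed linear functional of $\omega^{\rm in}$, up to a negligible error. This function is odd under $\omega\mapsto-\omega$, and so is its image on $I$.

*Step 4. Proof of (ii).* We have written $\mathcal S_0f$ as the sum of an element of $\mathcal V$, an odd function, and an error of norm at most $CM^2K^{-7/6}$. Average this identity over $O(d)$. The left side is unchanged and the odd function disappears. The element of $\mathcal V$ becomes a combination of $e_0$ and $e_2$. Since $7/6>9/8$, this proves (ii). $\square$

It remains to follow $e_2$. This direction is borderline, and the sign of a correction of order $u$ decides its fate.

**Lemma 4.3.** *If $I$ and $I'$ are interior, then*
$$
|\Lambda(\mathcal Sf)-\Lambda'(f)|\le CK^2uR^{-2}\|f\|_{k+1},\tag{4.3}
$$
$$
\|\mathcal Se_2'-e_2\|_k\le\vartheta R^2,\qquad\Lambda(\mathcal Se_2')=1-(\lambda/2-1)\tau+O(u).\tag{4.4}
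$$

*Proof.* The Leibniz rule gives
$$
\Lambda(\mathcal Sf)=m'\big[\Delta f-2\nabla W\cdot\nabla f+(|\nabla W|^2-\Delta W)f\big].\tag{4.5}
$$
Thus (4.3) follows from (4.1), (4.2) and (2.7).

Define $\bar E_z$ and $\bar e_2$ on the window $I'$, using the data of level $k$. Then $\mathcal S_0\bar e_2=e_2$ exactly, because $h_z$ is an eigenfunction.

For $|z|\le c/R'$, the function $e^{-z\cdot Y}(E_z'-\bar E_z)/\Psi^{I'}$ is bounded by $C$. By Proposition 3.1(c), its $L^1$ norm, conditionally on the core, is at most $\vartheta$. The same is then true of its $L^4$ norm. Cauchy's formula and Hölder's inequality give $\|e_2'-\bar e_2\|_{k+1}\le\vartheta R^2$. The first part of (4.4) now follows from Lemma 4.1.

Next apply (4.5) to $E_z'$. The term $|\nabla W|^2$ contributes $O(K^4u^2R^{-2})$. In the terms linear in $W$, we may replace $E'_zm'$ by $\bar E_zm$ at a cost $\vartheta uR^{-2}$. This follows from Proposition 3.1(c), (3.1) and the Cauchy–Schwarz inequality.

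The pairs of separation $\ell$ that straddle $s$ have measure $\ell\,d\ell$, and all of them lie in $I'$. Therefore
$$
\Lambda(\mathcal SE_z')=z\cdot z-\int_L^{L'}\ell\,\big(2z\cdot\Gamma_\ell[\nabla V](z)+\Gamma_\ell[\Delta V](z)\big)\,d\ell+O(\vartheta uR^{-2}).
$$
By Lemma 2.5 and Cauchy's estimate, the Laplacian at $z=0$ of the bracket equals
$$
R_\ell^{-\lambda}\big(4\Delta v(0)+\Delta^2v(0)+O((L/\ell)^{1/12})\big).
$$
Since $4\Delta v(0)+\Delta^2v(0)=\lambda(\lambda-2)c_\lambda$, dividing by $2d$ gives the second part of (4.4). $\square$

### 4.3. Proof of Theorem 2.1

Fix $K$ large enough for all the estimates above and below. Then choose $\varepsilon_0$ and $g_0$ as in Corollary 3.2. From now on, constants may depend on $K$, $\varepsilon$, $\sigma_0$ and the observable, except for those quoted from Section 4.2.

For $G=1$ or $G=\Phi-Q[\Phi]$, define test functions
$$
F_k=\frac{e^{-\kappa_k}}{Z}\,\mathsf E_k^{I_k,[0,1]}\big(e^{-(H-H_{L_k})}G\big),\qquad0\le k\le k_* .
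$$
They are $O(d)$-invariant and satisfy $F_k=\mathcal SF_{k+1}$. Moreover, $m_k[fF_k]=Q[fG]$ for any function $f$ of the piece on $I_k$.

At the top level, $e^{-\kappa}/Z\le C\Psi^{[0,1]}$ by (3.4), and $G$ has bounded derivatives. The proof of Lemma 4.1, with $[0,1]$ in place of $I'$ and no intermediate core, gives
$$
\|F_{k_*}\|_{k_*}\le C .
$$
The type of the window changes at most once as $k$ varies. At that step we use the bound $\|\mathcal S\|\le C$ from Lemma 4.1.

*Step 1. Proof of (i).* Take $G=1$, so that $m_k[F_k]=1$. At every step where the type does not change, Lemma 4.2(i) gives $\|F_k\|_k\le C+\frac12\|F_{k+1}\|_{k+1}$. Hence $\|F_k\|_k\le C$ for all $k$. By (4.1),
$$
Q[|f|]\le C\,m_{k-1}[\Psi_{k-1}^{I_k}f^2]^{1/2}
$$
for functions $f$ of the piece on $I_k$.

By time reversal we may assume $s\le1/2$ and $s<t$. If $t-s\le2L_{k_*}$, let $k\ge0$ be minimal with $t-s\le2L_k$, and take for $f$ a power of $|\omega_t-\omega_s|$. For $k=0$ use Brownian moments, and for $k\ge1$ use (2.7) and Corollary 3.2. For larger $t-s$, use (2.7) and (3.4) directly.

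*Step 2. Proof of (ii).* Let $j\le k_*$ be maximal with $|p|R_j\le c_1$. Since $H\ge H_{L_j}$, (2.6) and (3.4) give
$$
Q[e^{p\cdot\omega_1}]\le Ce^{\kappa_{k_*}-\kappa_j}\frac{\varphi_j(\varnothing)^2}{\varphi_{k_*}(\varnothing)^2}\,e^{C/L_j}\le e^{C/L_j}.
$$
The last inequality uses Proposition 3.1(a). By maximality of $j$ and Corollary 3.2, $1/L_j\le C(1+\sigma^2|p|^2+|p|^{\lambda/2})$.

*Step 3. Contraction.* Take $G=\Phi-Q[\Phi]$, so that $m_k[F_k]=0$. Suppose that $I_0$ is interior, and let $j\le k_*$ be the last level with an interior window. Lemma 4.2(i), applied to the terminal levels above $j$, gives
$$
\|F_j\|_j\le CK^{-(k_*-j)/3}\le CL_j^{1/3}.
$$

For $k\le j$, put
$$
x_k=\Lambda_k(F_k),\qquad y_k=R_k^{-2}\|F_k-x_ke_2\|_k .
$$
The map $f\mapsto f-m[f]e_0-\Lambda(f)e_2$ is bounded independently of $K$, and it kills $e_0$ and $e_2$. Also $R_{k+1}^2\le2KR_k^2$. Apply Lemmas 4.2(ii) and 4.3 to the two terms of
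$$
F_{k+1}=x_{k+1}e_2'+(F_{k+1}-x_{k+1}e_2').
$$
For large $K$ we get
$$
|x_k|\le(1-\tau_k/2)|x_{k+1}|+K^4u_k\,y_{k+1},\qquad y_k\le\tfrac12y_{k+1}+\vartheta|x_{k+1}| .
$$

Since $\tau_k\ge2u_k$ and $\vartheta\le K^{-4}/2$, this recursion preserves every box $\{|x|\le b,\ y\le K^{-4}b\}$. We may take $b=CL_j^{1/3}R_j^{-2}$, and conclude that
$$
\|F_0\|_0\le CR_0^2\,\frac{L_j^{1/3}}{D_jL_j}.
$$

The times $s$ that lead to a given $j$ form a set of measure at most $CL_j$. The times for which $I_0$ is terminal have measure at most $4a$, and for them Lemma 4.2(i) gives $\|F_0\|_0\le Ca^{1/3}$. Since $D_j\ge cL_j^{\varepsilon/\lambda}$ and $\varepsilon/\lambda<1/3$,
$$
\int_0^{1/2}\|F_0\|_0\,ds\le CR_0^2\sum_{j=0}^{k_*}\frac{L_j^{1/3}}{D_j}\le CR_0^2=C\sigma^2a.\tag{4.6}
$$

*Step 4. Proof of (iii).* The functional $e^{-H}G$ has bounded derivatives. Write $\Delta_s$ for the Laplacian associated with time $s$. Adding an independent Brownian motion of small variance, and applying Taylor's formula, gives the first identity below. The second is direct differentiation:
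$$
\partial_{\sigma^2}Q[\Phi]=\frac1{2Z}\int_0^1\mathbf P_1\big[\Delta_s(e^{-H}G)\big]\,ds,\qquad\partial_aQ[\Phi]=\int_0^{1-a}Q\big[V(\omega_{s+a}-\omega_s)\,G\big]\,ds .
$$
For $s\le1/2$, the first integrand is $\frac12\Lambda_0(F_0)$, including the prefactor, and the second is $m_0[V(\omega_{s+a}-\omega_s)F_0]$. By (4.1), they are at most $CR_0^{-2}\|F_0\|_0$ and $CR_0^{-\lambda}\|F_0\|_0$ respectively.

The class of observables is stable under time reversal, so the times $s>1/2$ are handled in the same way. By (4.6), the two derivatives are bounded by $C$ and by $C(\sigma^2a)^{1-\lambda/2}=C\sigma^{2-\lambda}a^{\varepsilon/2-1}$. $\square$

## Appendix: A perturbation lemma

We record the form of analytic perturbation theory [12] used above, because its constants must not depend on the space.

**Lemma A.1.** *Let $\Pi$ be a rank-one projection on a complex Banach space, with $\|\Pi\|\le C_0$. Let $N$ satisfy $N\Pi=\Pi N=0$ and $\|N\|\le1/4$. There are $\theta_0,C>0$, depending only on $C_0$, with the following property. If $\theta=\|T-\Pi-N\|\le\theta_0$, then $T$ has a simple eigenvalue $\mu$, with spectral projection $\Pi_T$, such that*
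$$
|\mu-1|+\|\Pi_T-\Pi\|\le C\theta,\qquad\|T^n(1-\Pi_T)\|\le C2^{-n}.
$$
*Both $\mu$ and $\Pi_T$ depend analytically on $T$.*

*Proof.* The resolvent of $\Pi+N$ is $(\zeta-1)^{-1}\Pi+(1-\Pi)(\zeta-N)^{-1}$. It is bounded by $C$ outside the open discs $|\zeta|<1/2$ and $|\zeta-1|<1/4$. By a Neumann series, the resolvent of $T$ exists there, is analytic in $T$, and differs from that of $\Pi+N$ by at most $C\theta$.

Integrate the resolvent, and $\zeta$ times the resolvent, around the second disc. This gives $\|\Pi_T-\Pi\|+\|T\Pi_T-\Pi\|\le C\theta$. Projections at distance less than $1$ have the same rank, so $\Pi_T$ has rank one and $|\mu-1|\le C\theta$. Integrating $\zeta^n$ times the resolvent around the first disc gives the last bound. $\square$
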